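# Deterministic Fully Dynamic Transitive Closure in Near-Quadratic Worst-Case Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demetrescu and Italiano showed that the transitive closure of an $n$-vertex digraph can be maintained deterministically with $O(n^2)$ amortized update time and constant query time. The known worst-case bounds either use randomization or exceed $n^2$ by a polynomial factor. We give a deterministic algorithm with $O(n^2\log^5 n)$ worst-case time per vertex update. This is optimal, up to the logarithmic factor, for maintaining the closure explicitly. The algorithm uses no fast matrix multiplication, and it extends to $(1+\varepsilon)$-approximate all-pairs distances in weighted digraphs.

## 1. Introduction

Let $G$ be a digraph on a fixed set $V$ of $n\ge2$ vertices. A *vertex update* inserts and deletes any edges incident to one vertex. We want to maintain the reachability matrix of $G$, so that a query takes one lookup. A single update can change $\Omega(n^2)$ entries of this matrix.

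### Previous results

| Source | Update time | Guarantee | Deterministic |
|---|---|---|---|
| King [K99] | $O(n^2\log n)$ | amortized | yes |
| Demetrescu–Italiano [DI01]; Roditty [R08] | $O(n^2)$ | amortized | yes |
| Sankowski [S04] | $O(n^2)$ | worst case | no (Monte Carlo) |
| van den Brand–Karczmarz [BK23] | $O(n^{2.293})$ and $O(n^{\omega-\epsilon_\omega})$ | worst case | yes |
| **This paper** | $O(n^2\log^5 n)$ | **worst case** | **yes** |

Here $\omega$ is the matrix multiplication exponent. The second bound of [BK23] applies when $\omega>2$, and has $0<\epsilon_\omega<\omega-2$. The recent bound $\omega\le 9/4$ [O26] lowers the exponents of [BK23], but they remain strictly above 2.

For $(1+\varepsilon)$-approximate all-pairs distances, the published worst-case bounds are $\tilde O(n^{2.045}/\varepsilon^2)$ with randomization [BN19], and $O(n^{2.293}/\varepsilon)$ deterministically on unweighted digraphs [BK23]. Both exponents depend on fast matrix multiplication. Without it, the best bound was Mao's randomized $\tilde O(n^{2.5})$, which holds even for exact distances [M24].

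### New results

**Theorem A.** The transitive closure of a digraph can be maintained explicitly and deterministically in $O(n^2\log^5 n)$ worst-case time per vertex update. Queries take $O(1)$ time, and the space is $O(n^2\log^3 n)$. Initialization takes $O(n^3)$ time, or $O(n^2)$ time for an edgeless graph.

**Theorem B.** Let the edge lengths be integers in $[1,W]$, and let $0<\varepsilon\le1$. A matrix of estimates satisfying
$$\operatorname{dist}(u,v)\le \operatorname{est}(u,v)\le(1+\varepsilon)\operatorname{dist}(u,v)$$
can be maintained deterministically in $\tilde O(n^2\varepsilon^{-3}\log(nW))$ worst-case time per vertex update.

The notation $\tilde O$ hides factors polylogarithmic in $n/\varepsilon$. We use a word RAM with $\Theta(\log n)$-bit words for Theorem A and $\Theta(\log(nW/\varepsilon))$-bit words for Theorem B.

Theorem A makes the quadratic bound of [DI01] worst-case, at a polylogarithmic cost. The amortized algorithm also allows an arbitrary set of edges to be deleted in one operation. We do not claim a near-quadratic worst-case bound for that operation: applied once to a complete three-layer graph, it computes an arbitrary Boolean matrix product. We also do not address the trade-offs with polynomial query time in [DI01, S04].

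### Ideas and credit

We keep an ordered list of *hubs* and count, for each pair of vertices, the hubs that connect the pair, as in [K99]. A hub is a whole directed path. Reachability through it is encoded by first and last positions, as in Thorup's planar oracles [T04].

Each stored fact has a witness walk, and we ensure that no vertex lies on many witnesses. Bounding this congestion by giving congested vertices higher priority comes from [ACK17, PW20]. Rebuilding at geometric time scales follows [PW20, M24], and exponential congestion weights are standard in online routing [AAFPW97].

Those dynamic congestion arguments lose a factor equal to the number of edges in a witness. Two ideas remove this loss.

1. **Promote a whole path.** When a newly found path has large congestion weight, it becomes a hub. This costs no more than promoting one vertex, and it removes more weight than the last batch of paths added.
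2. **Search through congested entries without replacing them.** A repaired witness may reuse an old witness as its prefix only if that prefix has small weight. Entries with heavy witnesses are searched again, but keep their old witnesses. Repairs therefore do not trigger further repairs.

The proofs are self-contained.

**Notation.** Logarithms are binary, and $L=\lceil\log n\rceil$. Paths are simple and may consist of one vertex. Walks may repeat vertices. For vertex weights $w$ and a walk or set $Q$, we write $w(Q)$ for the total weight of the *distinct* vertices of $Q$. Families of walks are multisets.

## 2. Snapshots

A *hub* is a directed path $H=(p_1,\dots,p_k)$ of $G$, and $|H|=k$. It has two *sides*. The forward side is this path in $G$. The backward side is the reversed path in the reversed graph. When discussing a side, we use its own edge directions and its own numbering $p_1,\dots,p_k$.

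A *snapshot* of $G$ contains an ordered list $H_1,\dots,H_r$ of hubs that together cover $V$. Hubs may overlap or repeat. For each side $\sigma$ and vertex $v$ there is an *entry* with a *label* $a_\sigma(v)\in\{0,\dots,k\}$. The labels satisfy two conditions.

- **(S)** If $a_\sigma(v)=j>0$, the entry stores a walk from $p_j$ to $v$, called its *witness*.
- **(C)** If $\sigma$ is a side of $H_i$, and some path from $p_j$ to $v$ avoids $H_1,\dots,H_{i-1}$, then $a_\sigma(v)\ge j$.

Witnesses need not avoid earlier hubs.

Write $a_i^+$ and $a_i^-$ for the forward and backward labels of $H_i$. The snapshot also stores the matrix
$$\operatorname{cnt}(u,v)=\bigl|\{i: a_i^-(u)+a_i^+(v)>|H_i|\}\bigr|.$$

**Lemma 1.** Vertex $u$ reaches $v$ if and only if $\operatorname{cnt}(u,v)>0$.

*Proof.* Use forward numbering. Suppose $a_i^-(u)+a_i^+(v)>k=|H_i|$. Then both labels are positive. By (S), $u$ reaches position $k+1-a_i^-(u)$ of $H_i$, and position $a_i^+(v)$ reaches $v$. The first position is at most the second, so $u$ reaches $v$.

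Conversely, take a path from $u$ to $v$. Let $H_i$ be the first hub in the list that meets it, say at $p_j$. By (C), $a_i^+(v)\ge j$ and $a_i^-(u)\ge |H_i|+1-j$. ∎

The witnesses of one side are stored in a rooted forest whose nodes carry vertices of $G$. A witness is given by a pointer to a node, and is read from the root down to that node.

**Lemma 2.** Suppose $q$ walks are stored in a forest with $F$ nodes. In $O(F+n+q)$ time we can compute $w(Q)$ for every stored walk $Q$, and the number of stored walks containing each vertex.

*Proof.* A depth-first traversal, with one counter per vertex, marks each node whose vertex does not occur at a proper ancestor. The weight of a walk is the sum over its marked nodes. The number of walks containing $x$ is the sum, over the marked nodes carrying $x$, of the number of pointers into their subtrees. ∎

Taking $w$ to be an indicator function shows which walks meet a given set.

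The *load* of a vertex is the number of entries whose witnesses contain it. Fix a sufficiently large absolute constant $c$. A snapshot has *depth* $d$ if:

- **(I1)** every vertex lies on at most $3d$ hubs;
- **(I2)** every vertex has load at most $c\,d\,n\log n$;
- **(I3)** the forest of each side has at most $dn$ nodes.

Such a snapshot has at most $6dn$ sides and occupies $O(d^2n^2)$ words.

**Proposition 3.** Suppose we are given a depth-$d$ snapshot of $G$ with $d\le L$, the adjacency matrix of a graph $G'$, and a nonempty set $D\subseteq V$ with $G-D=G'-D$. Then a depth-$(d+1)$ snapshot of $G'$ can be computed deterministically in $O(|D|\,n^2\log^4 n)$ time, without modifying the input.

A depth-1 snapshot of any graph can be computed from scratch in $O(n^3)$ time.

Sections 3 and 4 prove this proposition.

## 3. Updating a snapshot

We work on a copy of the old snapshot. To build from scratch, we run the same algorithm with an empty old list, $d=0$, and $D=V$.

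An old hub is *hit* if it meets $D$, and otherwise it *survives*. Hit hubs are discarded. The *seeds* are the following paths of $G'$:

- the one-vertex path $(x)$, for each $x\in D$;
- the maximal subpaths of each hit hub that avoid $D$.

An entry of a surviving hub is *broken* if its witness meets $D$.

Let $s$ be the number of seeds, $K$ the number of broken entries, and $\lambda=c\,d\,n\log n$ the old load bound. A hub with $m\ge1$ vertices in $D$ leaves at most $2m$ subpaths. Hence
$$s\le(1+6d)|D|,\qquad K\le\lambda|D|. \tag{1}$$

### Weights

Put $N=2n$ and $\theta=4Nn$. We use two integer vertex weight functions, $y$ and $z$. Both start at $4N$ on every vertex, so initially $y(V)=z(V)=\theta$.

Let $\mathcal T$ be a family of at most $N$ walks, and let $m(x)$ be the number of them that contain $x$. To *charge* $\mathcal T$ to a weight function $w$ means to set, for every $x$,
$$w(x)\leftarrow w(x)+m(x)\left\lfloor \frac{w(x)}{4N}\right\rfloor .$$
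Charging has two properties, stated in terms of the weights before the charge.

- **(W1)** The total $w(V)$ increases by at most $\frac1{4N}\sum_{Q\in\mathcal T}w(Q)$.
- **(W2)** No weight decreases or more than doubles. If $w(x)\ge4N$, then $w(x)$ is multiplied by at least $1+\frac{m(x)}{8N}\ge2^{m(x)/(8N)}$.

Property (W2) uses $\lfloor t\rfloor\ge t/2$ for $t\ge1$, and $1+t\ge2^t$ for $0\le t\le1$.

### Searches

A *search* takes a set $U\subseteq V$ and some *offers*. An offer is a positive label placed at a vertex of $U$. For each $v\in U$, the search returns the largest offer from whose vertex $v$ is reachable in $G'[U]$. It also returns a path in $G'[U]$ from that vertex to $v$, called the *tail* of $v$. Unreached vertices and vertices outside $U$ receive label 0.

To perform a search, keep the largest offer at each vertex and process the offers in decreasing order. From each offered vertex that is still unvisited, run a depth-first search through unvisited vertices. After each such run, the visited set is closed under the edges of $G'[U]$, so the labels are correct. With bucket sorting, this takes $O(n+n|U|)$ time after the offers are read. The tails form a forest with at most $|U|$ nodes.

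### The algorithm

The algorithm builds a list of *opened* hubs. Let $X$ be the union of their vertex sets, initially empty. There are three procedures.

**Open($H$).**

1. Set $U=V\setminus X$. Then append $H$ to the list of opened hubs, add its vertices to $X$, and set $z$ to zero on them.
2. For each side of $H$, search in $U$ with offer $j$ at every $p_j\in U$. Store the returned labels, with the tails as witnesses.
3. Call Balance once, on the tails of both sides.

**Balance($\mathcal T$).** Do nothing if $\mathcal T$ is empty. Otherwise:

1. Choose $Q\in\mathcal T$ maximizing $z(Q)$, and record $q=z(Q)$.
2. Charge $\mathcal T$ to $z$.
3. If $q>\theta$, *promote* $Q$ by calling Open($Q$). Reverse $Q$ first if it came from a backward side.

**Repair($\sigma$)**, for a side $\sigma$ of a surviving hub.

1. Call an unbroken entry of $\sigma$ with positive label *heavy* if its witness currently has $y$-weight greater than $\theta$, and *usable* otherwise. Let $R$ be the set of vertices whose entries are broken or heavy. Set $U=R\setminus X$.
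2. Make the following offers, each with an associated *head*.
   - At each $p_j\in U$, offer $j$ with an empty head.
   - For each edge $(w,v)$ of $G'$ with $v\in U$ and the entry of $w$ usable, offer $a_\sigma(w)$ at $v$. Its head is the old witness of $w$.
3. Search in $U$. Replace **only the broken entries** by the returned labels. The witness of a new positive label is the head of the chosen offer followed by the tail.
4. Charge the heads of these new witnesses to $y$. Then call Balance on their tails.

In step 3, the new witnesses are stored by attaching each search tree below the last node of its head, or as a new tree if the head is empty.

**Main procedure.** First call Open on every seed. Then call Repair once on every side of every surviving hub. The new list consists of the opened hubs in order of opening, followed by the surviving hubs in their old order.

Finally, update $\operatorname{cnt}$. Subtract the contribution of each hit hub and add that of each opened hub, in $O(n^2)$ time per hub. Apply the label changes of surviving hubs one at a time. Each affects one row or one column and takes $O(n)$ time.

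## 4. Analysis

The weight $z$ is always zero on $X$. A promoted tail has positive weight, so every promotion enlarges $X$. There are therefore at most $n$ promotions, and the algorithm terminates. Every charged family has at most $2n=N$ walks, as required.

**Lemma 4.** The output is a snapshot of $G'$.

*Proof.* The seeds and the surviving hubs cover $V$. Surviving hubs and unbroken witnesses avoid $D$, so they exist in $G'$. Nonempty heads are unbroken witnesses, and tails and connecting edges are taken from $G'$. This proves (S).

For an opened hub, $U$ is the complement of the union of the earlier hubs. Thus (C) follows from the definition of a search.

Now take a side $\sigma$ of a surviving hub $H$. Let $Q$ be a path of $G'$ from $p_j$ to $v$ that avoids all hubs preceding $H$ in the new list. Then $Q$ avoids the final set $X$, which contains $D$ and all vertices of hit hubs. So $Q$ is also a path of $G$, and it avoids all hubs preceding $H$ in the old list. Applying the old condition (C) to the prefixes of $Q$ shows that every vertex of $Q$ had label at least $j$.

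If the entry of $v$ is unbroken, it keeps its label and we are done. Otherwise $v\in R$. Since $Q$ avoids $X$, each vertex of $Q$ either has a usable entry or belongs to $U$.

- If $Q$ lies entirely in $U$, the offer $j$ at $p_j$ reaches $v$.
- Otherwise, let $w$ be the last vertex of $Q$ with a usable entry. The next vertex receives an offer of at least $j$, and the rest of $Q$ lies in $U$.

In both cases the new label of $v$ is at least $j$. ∎

**Lemma 5 (tails).** Let $p$ be the number of promotions.

(a) We have $p\le2+s/2+K/(2N)$.

(b) Every vertex lies on $O(N\log n)$ of the tails passed to Balance.

(c) Every vertex lies on at most two promoted tails.

*Proof.* (a) Consider a call of Balance with $b\le N$ tails. By (W1), charging increases $z(V)$ by at most $bq/(4N)\le q/4$.

If the call promotes $Q$, the first step of Open($Q$) removes weight at least $q$. The charge and this step together decrease $z(V)$ by at least $3q/4>3\theta/4$. If the call does not promote, it increases $z(V)$ by at most $b\theta/(4N)$. Nothing else increases $z$.

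At most $K+N(s+p)$ tails are passed to Balance in total. Since the final weight is nonnegative,
$$0\le\theta+\frac{\theta\,(K+N(s+p))}{4N}-\frac{3\theta p}{4}.$$
Rearranging gives (a).

(b) The same accounting, with (W2) for the moment just after a promoting charge, shows that at all times
$$z(V)\le2\theta\Bigl(1+\frac K{4N}+\frac{s+p}4\Bigr).$$
This is $n^{O(1)}$, with constants independent of $c$, because $K\le6dn^2$, $s\le(1+6d)n$ and $p\le n$.

While $x\notin X$, its weight starts at $4N$ and never decreases. By (W2), only $O(N\log n)$ tails containing $x$ are charged during that time.

Suppose $x$ enters $X$ in some call of Open. Every set $U$ defined after that moment excludes $x$. So the only further tails containing $x$ are those of that same call, and there are at most $N$ of them.

(c) If a tail containing $x$ is promoted while $x\notin X$, then $x$ immediately enters $X$. This happens at most once. If it is promoted while $x\in X$, then, as in (b), it was produced by the call of Open that added $x$ to $X$. At most one tail of that call is promoted. ∎

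**Lemma 6 (heads).**

(a) Every vertex lies on at most $8N\log(2n)$ of the charged heads.

(b) Over all calls of Repair, at most $\lambda(1+K/(4N))$ entries are declared heavy.

*Proof.* Every head has $y$-weight at most $\theta$ just before it is charged. So $y(x)$ can increase only when $y(x)\le\theta$, and hence $y(x)\le2\theta$ always. Since $2\theta/(4N)=2n$, part (a) follows from (W2).

At most $K$ heads are charged in total. By (W1), the final weights $y^*$ satisfy
$$y^*(V)\le\theta\Bigl(1+\frac K{4N}\Bigr).$$
Every vertex lies on at most $\lambda$ old witnesses, so
$$\sum_{Q\text{ an old witness}}y^*(Q)\le\lambda\,y^*(V).$$
The weights $y$ never decrease. Each entry declared heavy therefore contributes more than $\theta$ to the left side. Each entry is examined in at most one call of Repair, which proves (b). ∎

These proofs also show that all weights fit in $O(1)$ words.

**Proof of Proposition 3.** By Lemma 4, it remains to check the depth and the running time.

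*(I1).* A vertex outside $D$ lies on as many seeds and surviving hubs as it did old hubs. A vertex in $D$ lies on one seed and no surviving hub. By Lemma 5(c), each vertex now lies on at most $\max(3d,1)+2\le3(d+1)$ hubs.

*(I2).* Every new witness consists of a charged tail, possibly preceded by a charged head. By Lemmas 5(b) and 6(a), each load increases by $O(n\log n)$. The implied constant is absolute, and we choose $c$ at least that large.

*(I3).* Each side is searched once, so its forest gains at most $n$ nodes.

*Time.* Copying the snapshot takes $O(n^2\log^2n)$ time. The same bound covers a constant number of applications of Lemma 2 to each surviving side. These identify the broken and heavy entries, and perform the charges and maximizations arising from its repair.

Each hit or opened hub costs $O(n^2)$. By (1) and Lemma 5(a), there are $O(|D|\log^2n)$ such hubs.

The offers, search and count changes of one repair cost $O(n+n|R|)$. By (1) and Lemma 6(b),
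$$\sum_{\text{repairs}}|R|\le K+\lambda\Bigl(1+\frac K{4N}\Bigr)=O(|D|\,n\log^4n).$$
The total time is therefore $O(|D|\,n^2\log^4n)$.

When building from scratch, there are $n$ seeds, at most $n$ promotions and no repairs. This takes $O(n^3)$ time. ∎

## 5. Worst-case scheduling: proof of Theorem A

Let $G_t$ be the graph after update $t$. For each level $0\le j\le L$ and each multiple $t$ of $2^j$, we construct a snapshot $S_{j,t}$ of $G_t$ with depth $L-j+1$.

All the $S_{j,0}$ equal one depth-1 snapshot computed at initialization. It also satisfies the conditions for every larger depth. For an edgeless graph, the $n$ one-vertex hubs give such a snapshot in $O(n^2)$ time.

For $t>0$, *job* $(j,t)$ constructs $S_{j,t}$ as follows.

- If $j=L$, it builds the snapshot from scratch.
- If $j<L$, it applies Proposition 3 to $S_{j+1,t'}$, where
$$t'=\max\bigl\{0,\ 2^{j+1}\bigl(\lfloor t/2^{j+1}\rfloor-1\bigr)\bigr\}.$$
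The set $D$ consists of the vertices updated at times $t'+1,\dots,t$. Thus $1\le|D|\le t-t'\le3\cdot2^j$.

In both cases the job takes $O(2^jn^2\log^4n)$ time, since $2^L\ge n$.

At update $t$, give the job a private copy of the adjacency matrix of $G_t$, together with $D$. Run it for $O(n^2\log^4n)$ steps during each of the updates $t,\dots,t+2^j-1$, so that it finishes by the last of them.

Its input snapshot is ready when it starts. Indeed, if $t'>0$, job $(j+1,t')$ finishes by update $t'+2^{j+1}-1<t$.

At most one job per level is active at a time. Each update therefore takes $O(n^2\log^5n)$ time. Job $(0,t)$ finishes during update $t$, and by Lemma 1 its count matrix gives the transitive closure of $G_t$.

Every job that reads $S_{j+1,t'}$ finishes before update $t'+2^{j+2}$. So a constant number of reusable memory regions per level suffices, each of $O(n^2\log^2n)$ words. The total space is $O(n^2\log^3n)$. ∎

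## 6. Approximate distances: proof of Theorem B

Put $h=L+1$, fix an integer $B\ge h$, and put $M=B+h+2$. We first allow nonnegative edge lengths $\ell$, and approximate all distances up to $B$ with additive error $O(\log^2n)$. Scaling then gives the theorem.

### 6.1 An approximate search

An offer is now a triple $(x,j,\gamma)$, consisting of a vertex $x\in U$, a label $1\le j\le n$ and a cost $\gamma\ge0$. A *route* is an offer followed by a walk from $x$ in $G'[U]$, called its tail. The route has label $j$, and its cost is $\gamma$ plus the length of the tail.

The next lemma uses divide and conquer over the labels, in the spirit of [T04] and of offline incremental shortest paths [GK25].

**Lemma 7.** For every $v\in U$ and $b\in\{0,\dots,B\}$, we can return either label 0 or a route to $v$ of cost at most $b+h+1$, with the following guarantee. If some route to $v$ has label $j$ and cost at most $b+1$, the returned label is at least $j$.

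The time is $O(n+Mhn|U|)$ plus the time to read the offers. The tails are stored in a forest with at most $Mh|U|$ nodes. Each tail consists of at most $h$ paths joined by edges.

*Proof.* For $0\le j\le2^h$, let $\delta_j(v)$ be the least cost of a route to $v$ with label at least $j$, or $\infty$ if there is none. This is nondecreasing in $j$, and $\delta_{2^h}\equiv\infty$.

In $h$ rounds we compute integers $f_j(v)\in[0,M]$, nondecreasing in $j$, such that:

1. if $j\ge1$ and $f_j(v)<M$, we store a route to $v$ with label at least $j$ and cost at most $f_j(v)$;
2. if $f_j$ is computed in round $i$, then $f_j(v)\le\delta_j(v)+i$.

In round 0, set $f_0\equiv0$ and $f_{2^h}\equiv M$. In round $i\ge1$, treat the midpoint $m$ of every two consecutive indices $l<r$ from earlier rounds.

Call $v\in U$ *active* if $f_l(v)<f_r(v)$. For an inactive $w\in U$, set $f_m(w)=f_r(w)$ and inherit its route, if any, from index $r$. Then
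$$f_m(w)=f_r(w)=f_l(w)\le\delta_m(w)+i-1. \tag{2}$$

Run Dijkstra's algorithm on the active vertices. The initial key of $v$ is the minimum of:

- the costs of the offers at $v$ with label at least $m$;
- the values $f_r(w)+\ell(w,v)$, over edges from inactive $w\in U$ with $f_r(w)<M$.

Let $g(v)$ be the resulting distance, and set
$$f_m(v)=\min\bigl\{f_r(v),\ \max\{f_l(v),\lceil g(v)\rceil\}\bigr\}.$$
If this equals $f_r(v)$, inherit the route from index $r$. Otherwise $g(v)\le f_m(v)$, and we use the Dijkstra path, appended to the offer or stored route from which it started. This preserves monotonicity and property 1.

For property 2, let $v$ be active with $\delta_m(v)<\infty$, and take a route attaining $\delta_m(v)$. If all its vertices are active, then $g(v)\le\delta_m(v)$. Otherwise, let $w$ be its last inactive vertex.

- If $f_r(w)=M$, then (2) gives $f_m(v)\le M\le\delta_m(v)+i-1$, as required.
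- If $f_r(w)<M$, then (2) gives $g(v)\le\delta_m(v)+i-1$.

Whenever $g(v)\le\delta_m(v)+i-1$, both $\lceil g(v)\rceil$ and $f_l(v)$ are at most $\delta_m(v)+i$. So property 2 holds.

For the pair $(v,b)$, return the stored route of the largest $j\ge1$ with $f_j(v)\le b+h+1$, or label 0 if there is no such $j$. Since $b+h+1<M$, properties 1 and 2 give the guarantee.

In one round, the differences $f_r(v)-f_l(v)$ sum to $M$. So each vertex is active in at most $M$ intervals per round. Each such occurrence costs $O(n)$ time and at most one forest node. The inactive cases, the output, and a table of the cheapest offer for each vertex and label threshold fit within the stated time. Each round extends a tail by at most one path. ∎

### 6.2 Distance snapshots

Hubs must now have length at most 1. Each side has an entry $a_\sigma(v,b)$ for every vertex $v$ and budget $b\in\{0,\dots,B\}$. At depth $d$ we require:

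- **(S′)** A positive label $a_\sigma(v,b)=j$ has a witness from $p_j$ to $v$ of length at most $b+d(h+1)$.
- **(C′)** If a path from $p_j$ to $v$ of length at most $b$ avoids all earlier hubs, then $a_\sigma(v,b)\ge j$.

For $0\le t\le2B$, store
$$\operatorname{cnt}(u,v,t)=\bigl|\{(i,b,b'): b+b'=t,\ a_i^-(u,b)+a_i^+(v,b')>|H_i|\}\bigr|.$$
Put $E=2(L+1)(h+1)+1$. The estimate for $(u,v)$ is $E$ plus the least $t$ with positive count, or $\infty$ if there is none.

Suppose $d\le L+1$. A positive count gives two witnesses joined by part of a hub, of total length at most $t+E$. So the estimate is never too small.

If $\operatorname{dist}(u,v)\le B$, split a shortest path at a vertex of the first hub in the list that meets it. Round up the lengths of the two parts and apply (C′). This gives a positive count with $t\le\operatorname{dist}(u,v)+2$. The additive error is therefore at most $E+2$.

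### 6.3 Updating a distance snapshot

Use the algorithm of Section 3 with the search of Lemma 7 and with
$$\kappa=M+h,\qquad N=2\kappa n(B+1)=O(B^2n),\qquad\theta=4Nn.$$
Hub vertices make the offers $(p_j,j,0)$. There are two further changes.

**Repair.** Let $R$ contain every vertex that has at least one broken or heavy entry, and let $U=R\setminus X$. For each edge $(w,v)$ with $w\notin R$ and $v\in U$, and each $b$ with $a_\sigma(w,b)>0$, make the offer
$$\bigl(v,\ a_\sigma(w,b),\ b+\ell(w,v)\bigr).$$
Its head is the witness of $(w,b)$. There are $O(Bn|U|)$ offers. As before, only broken entries are replaced.

**Promotion.** A tail consists of at most $h$ paths and has length less than $M$. Cut each path greedily into vertex-disjoint subpaths of length at most 1. Each completed piece, together with the edge omitted after it, has length greater than 1. So there are at most $\kappa$ pieces, and each vertex lies on at most $h$ of them.

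Open all these pieces in a single call. That is, first set $U=V\setminus X$. Then append the pieces to the list, add their vertices to $X$, and zero $z$ on them. Search all their sides in this same $U$, and call Balance once on all the resulting tails. There are at most $N$ such tails.

*Correctness.* The length of a new witness exceeds the cost of its route by at most $d(h+1)$, the slack of its head. Lemma 7 therefore gives (S′) at depth $d+1$.

For an opened hub, $U$ contains every vertex outside the earlier hubs, so (C′) holds.

For a surviving hub, take a path $Q$ as in (C′). As in Lemma 4, it is also a path of the old graph that avoids all previously earlier hubs. So an unbroken entry already satisfies (C′). Suppose the entry $(v,b)$ is broken.

- If $Q\subseteq R$, then $Q\subseteq U$, and $Q$ is a route with label $j$ and cost at most $b$.
- Otherwise, let $w$ be the last vertex of $Q$ outside $R$, at distance $\beta$ along $Q$. The old condition (C′) gives $a_\sigma(w,\lceil\beta\rceil)\ge j$. The corresponding offer and the rest of $Q$ form a route of cost at most $b+1$.

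In both cases Lemma 7 returns a label of at least $j$.

*Sizes.* Every charge involves at most $N$ walks. Every call of Open produces at most $N$ tails and calls Balance once. Every promotion zeroes $z$ on the entire promoted tail. Hence the proofs of Lemmas 5 and 6 apply, with $\lambda$ the old load bound. The quantities $s$, $K$ and $N$ are now polynomial in $nB$, so $\log(nB)$ replaces $\log n$ in Lemma 5(b).

By induction on the depth, the size conditions become:

- every vertex lies on at most $3hd$ hubs;
- every load is $O(dN\log(nB))$;
- every forest has at most $dMhn$ nodes.

Consequently, there are $\tilde O(|D|)$ hit hubs, seeds and promotions. There are $\tilde O(|D|N)$ broken or heavy entries.

*Time.* Copying and traversing the old snapshot costs $\tilde O(Bn^2)$. There are $\tilde O(|D|B)$ hit or opened hubs, each costing $\tilde O(B^2n^2)$ for searches and counts. A repair costs an additional $\tilde O(Bn)$ per vertex of $R$, and $O(Bn)$ per changed label to update the counts.

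The total is $\tilde O(|D|B^3n^2)$. This includes building from scratch, where $D=V$. The schedule of Section 5 therefore gives $\tilde O(B^3n^2)$ worst-case time per update.

### 6.4 Scaling

Choose $B=\lceil2(E+2)/\varepsilon\rceil=O(\varepsilon^{-1}\log^2n)$. For each $i=0,\dots,\lceil\log(nW)\rceil$, run one copy of the structure with lengths measured in units of $2^i/B$. The scaled lengths have common denominator $2^i$, so all arithmetic is exact.

For $u\ne v$, store the smallest estimate after converting back to the original units. For $u=v$, store zero. No copy underestimates a distance. If $2^{i-1}<\operatorname{dist}(u,v)\le2^i$, then copy $i$ has error at most
$$(E+2)\,2^i/B\le\varepsilon2^{i-1}\le\varepsilon\operatorname{dist}(u,v).$$
The total worst-case update time is $\tilde O(n^2\varepsilon^{-3}\log(nW))$. This proves Theorem B. ∎
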